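\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\ovl}{\overline}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\begin{center}
{\LARGE CONTRACTIVE HOMOTOPIES FOR THE\\[4pt] HOCHSCHILD COHOMOLOGY OF\\[8pt] VON NEUMANN ALGEBRAS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
We show that the bounded Hochschild complex of every von Neumann algebra has a linear contracting homotopy of norm one, that this bound is optimal, and that the homotopy can be made to commute with all automorphisms precisely when the algebra is finite.
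\end{abstract}

\section{Introduction}\label{sec1}

Kadison \cite{K} and Sakai \cite{S} proved that derivations of a von Neumann algebra $M$ are inner. The higher groups $H^n(M,M)$ were then studied by Johnson, Kadison and Ringrose \cite{JKR,KR}, and the assertion that they all vanish became the Kadison--Ringrose conjecture. Complete boundedness settled it for algebras with no type II$_1$ summand (see \cite{CES,SSbook}), and later in the presence of a Cartan subalgebra \cite{SSam} or of property $\Gamma$ \cite{CPSS}. Pop and Smith \cite{PS} showed that $H^2(M\ovl\otimes N,M\ovl\otimes N)=0$ for type II$_1$ algebras $M$ and $N$. In their work the equation $\phi=\partial\xi$ is solved with $\|\xi\|\le K\|\phi\|$, where $K$ is an absolute constant obtained by contradiction.

The full conjecture has recently been proved by OpenAI \cite{OAI}. For a \emph{separately normal} cocycle on a type II$_1$ algebra with a faithful normal trace, that argument produces a primitive with $\|\xi\|\le\|\phi\|$. Other cocycles and other types are reached through the classical reductions. These add further coboundaries, and the final theorem of \cite{OAI} asserts no bound.

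In this paper we obtain the optimal bound for all algebras, all cocycles and all degrees. For every von Neumann algebra $M$ we construct linear maps $h_n$, from bounded $n$-cochains to bounded $(n-1)$-cochains, such that
\begin{equation}\label{eq1.1}
\partial h_n+h_{n+1}\partial=\mathrm{id},\qquad \|h_n\|\le1,\qquad n\ge1
\end{equation}
(Theorem \ref{main}). The bound cannot be lowered in any even degree, even for a nonlinear choice of primitives, so the best value of the Pop--Smith constant is $K=1$. Unless $M$ is of finite type I, it cannot be lowered for a linear choice in any odd degree either (Proposition \ref{sharp}). For finite algebras, which include the tensor products of \cite{PS}, our homotopy is canonical. A cocycle which is invariant under an arbitrary group of automorphisms therefore has an invariant primitive of no larger norm. The existence of an equivariant homotopy characterizes finiteness (Theorem \ref{equiv}).

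These results come from a Dixmier type theorem for linear maps. If $T\colon M\to M$ is bounded, then the closed convex hull of the maps $x\mapsto v^*T(vx)$, with $v$ an isometry in $M$, contains a module map, and this module map is unique when $M$ is finite. Christensen and Sinclair \cite{CS} constructed a projection from \emph{completely} bounded maps onto module maps by averaging. Our theorem gives such a projection on all bounded maps. The passage from a projection to a primitive is known; see \cite{SSbook,SSam,OAI}.

For existence in the type II$_1$ case we quote the Liouville theorem of \cite{OAI}, and need only remove its continuity and separability hypotheses. That theorem depends on a trace, and the type III case requires a different argument, which uses neither free independence nor complete boundedness. Its first step is in the spirit of \cite{CS}. Its second step tests a map on the powers of an element multiplied by a generic unitary, a device suggested by the work of Popa \cite{Po} and of Galatan and Popa \cite{GP} on derivations. The type III argument and the uniqueness theorem are the main new ingredients.

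Section \ref{sec2} sets up the averaging and records the results that we quote. Section \ref{sec3} treats countably decomposable algebras of types II$_1$ and III. In Section \ref{sec4} we pass to arbitrary algebras, prove \eqref{eq1.1} and show that it is sharp. Section \ref{sec5} concerns uniqueness and equivariance. Background on cohomology may be found in \cite{SSbook}, and on comparison theory and modular theory in \cite{T}.

\section{Preliminaries and notation}\label{sec2}

Throughout, $M$ is a nonzero von Neumann algebra with identity $I$, center $Z(M)$ and unitary group $\cl U(M)$. We write $\cl L^n(M,M)$ for the space of bounded $n$-linear maps from $M\times\cdots\times M$ to $M$, and put $\cl L^0(M,M)=M$. The coboundary of $y\in M$ is $\partial y(x)=xy-yx$, and that of $\phi\in\cl L^n(M,M)$ is
\begin{align}
\partial\phi(x_0,\dots,x_n)={}&x_0\phi(x_1,\dots,x_n)+\sum_{j=1}^n(-1)^j\phi(x_0,\dots,x_{j-1}x_j,\dots,x_n)\notag\\
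&+(-1)^{n+1}\phi(x_0,\dots,x_{n-1})x_n.\label{eq2.1}
\end{align}
A \emph{primitive} of a cocycle $\phi$ is a cochain $\xi$ with $\partial\xi=\phi$.

We abbreviate $\cl L^1(M,M)$ to $\cl L(M)$ and give it the point-ultraweak topology, in which closed balls are compact. A map $T\in\cl L(M)$ is \emph{$B$-modular}, for a subset $B\subseteq M$, if $T(bx)=bT(x)$ for $b\in B$ and $x\in M$. The $M$-modular maps are called \emph{module maps}. They are the right multiplications $R_y(x)=xy$. For an isometry $v\in M$ put
\begin{equation}\label{eq2.2}
T^v(x)=v^*T(vx),\qquad x\in M.
\end{equation}
Then $(T^v)^w=T^{vw}$, and $T\mapsto T^v$ is continuous, contractive and fixes module maps.

Let $K(T)$ be the closed convex hull of all the maps $T^v$. It is compact, it lies in the ball of radius $\|T\|$, and $K(S)\subseteq K(T)$ for $S\in K(T)$. Averaging over an amenable subgroup $G$ of $\cl U(M)$ shows that $K(T)$ contains a $G$-modular map. In particular it contains a $Z(M)$-modular map $S$, and all members of $K(S)$ are then $Z(M)$-modular. We say that $M$ has the \emph{averaging property} if $K(T)$ contains a module map for every $T\in\cl L(M)$. Abelian algebras have this property by the preceding remark.

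\begin{lem}\label{net}
If $M$ has the averaging property, then there is a net $(\nu_\alpha)$ of finitely supported probability measures on the isometries of $M$ such that $\int T^v\,d\nu_\alpha(v)$ converges to a module map for every $T\in\cl L(M)$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the closure, in the compact space $\prod_TK(T)$, of the set of operators $T\mapsto\int T^v\,d\nu(v)$ with $\nu$ finitely supported. These operators are continuous and form a semigroup, so $\Sigma$ is closed under composition. Moreover $\{\sigma(T)\colon\sigma\in\Sigma\}=K(T)$. Suppose that $\sigma\in\Sigma$ sends $T_1,\dots,T_{k-1}$ to module maps, and choose $\sigma'\in\Sigma$ sending $\sigma(T_k)$ to a module map. Then $\sigma'\sigma$ sends all of $T_1,\dots,T_k$ to module maps. By compactness, one element of $\Sigma$ does this for every $T$.
\end{proof}

We will use three results from the literature. The first is stated in \cite{OAI} with the unitaries on the right, and our version follows on passing to the opposite algebra. As usual, $\|x\|_2=\tau(x^*x)^{1/2}$ for a trace $\tau$.

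\begin{lem}[the Liouville theorem in Section 3 of \cite{OAI}]\label{liouville}
Let $Q$ be a type {\rm II}$_1$ von Neumann algebra with separable predual and a faithful normal tracial state. There is a countably supported probability measure $\mu$ on $\cl U(Q)$ with the following property. If $T\in\cl L(Q)$ is $\|\cdot\|_2$-continuous on bounded sets and $T=\int T^u\,d\mu(u)$, then $T$ is a module map.
\end{lem}

\begin{lem}[the little Grothendieck inequality, \cite{Pi,H}]\label{groth}
For each bounded linear map $T$ from a $C^*$-algebra $A$ to a Hilbert space there are states $f$ and $g$ on $A$ such that
\[
\|Tx\|^2\le\|T\|^2\bigl(f(x^*x)+g(xx^*)\bigr),\qquad x\in A.
\]
\end{lem}

\begin{lem}[special case of Theorem 11.1 in \cite{HS}]\label{central}
A countably decomposable type {\rm III} von Neumann algebra has a faithful normal state whose centralizer is of type {\rm II}$_1$.
\end{lem}

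\section{Countably decomposable algebras}\label{sec3}

In this section we prove the averaging property for countably decomposable algebras of types II$_1$ and III. We begin with the finite case, where the point is to dispose of singular maps.

\begin{pro}\label{II1}
A type {\rm II}$_1$ von Neumann algebra $M$ with a faithful normal tracial state $\tau$ has the averaging property.
\end{pro}

\begin{proof}
Fix $T\in\cl L(M)$. Let $\widetilde T\colon M^{**}\to M$ be its normal extension, and let $z\in M^{**}$ be the central projection supporting the normal functionals of $M$. Then $T=T_1+T_2$, where $T_1(x)=\widetilde T(zx)$ and $T_2(x)=\widetilde T((I-z)x)$. Lemma \ref{groth} gives a positive functional $\psi$ with $\|Tx\|_2^2\le\psi(x^*x+xx^*)$. By the Kaplansky density theorem this inequality persists for $\widetilde T$ on $M^{**}$. Thus
\begin{equation}\label{eq3.1}
\|T_jx\|_2^2\le\psi_j(x^*x+xx^*),\qquad x\in M,\ j=1,2,
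\end{equation}
where $\psi_1$ and $\psi_2$ are the normal and singular parts of $\psi$.

Let $F\subseteq M$ be finite and let $\eps>0$. The positive functional $a\mapsto\psi_2(a+\sum_{x\in F}x^*ax)$ is singular. By \cite[Theorem III.3.8]{T} and a maximality argument, it vanishes on a projection $p$ with $\tau(I-p)<\eps^2$. Then $T_2(px)=0$ for $x\in F$ by \eqref{eq3.1}. With $u=2p-I$ we get
\[
\tfrac12(T_2+T_2^u)(x)=(I-p)T_2((I-p)x),\qquad x\in F,
\]
which has $\|\cdot\|_2$-norm at most $\eps\|T\|\|x\|$. So there is a net of averages of $T_2$ converging to $0$. The same averages of $T$ have a cluster point $S\in K(T)\cap K(T_1)$.

By \eqref{eq3.1}, for each $\eps>0$ there is $\delta>0$ such that $\|T_1x\|_2\le\eps$ whenever $\|x\|\le1$ and $\|x\|_2\le\delta$. Isometries in $M$ are unitary, so every member of $K(T_1)$ satisfies this condition with the same $\delta$. In particular the members of $K(S)$ are $\|\cdot\|_2$-continuous on bounded sets.

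Let $Q\subseteq M$ be a unital type II$_1$ subalgebra with separable predual and trace preserving conditional expectation $E_Q$. Take $\mu$ from Lemma \ref{liouville}. The Markov--Kakutani theorem gives $S'\in K(S)$ with $S'=\int (S')^u\,d\mu(u)$. For each $c\in M$, Lemma \ref{liouville} applies to the map $x\mapsto E_Q(S'(x)c)$ on $Q$, and so $\tau(S'(x)c)=\tau(xS'(I)c)$ for $x\in Q$. Hence $S'(x)=xS'(I)$ for $x\in Q$. Every finite subset of $M$ lies in such a $Q$, and compactness of $K(S)$ completes the proof.
\end{proof}

For the rest of this section $M$ is countably decomposable and of type III. Each projection is then equivalent to its central support. Fix a $Z(M)$-modular $T\in\cl L(M)$ and put $C=\|T\|$. By Zorn's lemma, $K(T)$ contains a minimal nonempty closed convex set $K$ which is invariant under all the operations \eqref{eq2.2}. For $S\in K$ we write
\[
D_S(x,b)=S(xb)-xS(b),\qquad x,b\in M.
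\]
The next lemma shows that, for a partition of $I$ into many projections $q$, most of the maps $D_S(\cdot,q)$ are small in norm.

\begin{lem}\label{nested}
Let $\eps>0$. To each $b\in M$ there corresponds a central projection $z(b)$ such that
\begin{itemize}
\item[\rm(i)] $\|(I-z(b))D_S(x,b)\|\le8\eps\|x\|$ for all $S\in K$ and $x\in M$;
\item[\rm(ii)] $\sum_{l=1}^kz(b_l)\le C^2\eps^{-2}I$ whenever $\sum_{l=1}^kb_l^*b_l\le I$.
\end{itemize}
\end{lem}

\begin{proof}
For a central projection $e$, consider the following condition on $S\in K$:
\begin{equation}\label{eq3.2}
\|e\,aS(xb)\|\le\eps\quad\text{for all contractions $a,x\in M$ with $ax=0$.}
\end{equation}
The maps satisfying it form a closed convex set. This set is invariant, because $(av^*)(vx)=ax$ for an isometry $v$. By minimality, \eqref{eq3.2} holds for all $S\in K$ or for none. Let $I-z(b)$ be the largest central projection $e$ for which it holds.

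(i) For a projection $p$ we have $D_S(p,b)=(I-p)S(pb)-pS((I-p)b)$, so $\|(I-z(b))D_S(p,b)\|\le2\eps$. Positive contractions are norm limits of convex combinations of projections, and (i) follows on splitting $x$ into four positive parts.

(ii) After relabeling, it suffices to show that $N\eps^2\le C^2$ whenever $z_0=z(b_1)\cdots z(b_N)$ is nonzero. Fix $S_0\in K$. We construct isometries $v_l$, contractions $x_l$ and nonzero central projections $z_l\le z_{l-1}$, for $1\le l\le N$, such that
\begin{equation}\label{eq3.3}
v_l^*x_l=0,\qquad y_ly_l^*\ge\eps^2z_l,
\end{equation}
where $y_l=v_l^*S_{l-1}(x_lb_l)$ and $S_l=S_{l-1}^{v_l}$.

Since $0\ne z_{l-1}\le z(b_l)$, condition \eqref{eq3.2} fails for $e=z_{l-1}$, $S=S_{l-1}$ and $b=b_l$. So there are a contraction $x$ and a projection $a\le z_{l-1}$, with $ax=0$, such that $y=aS_{l-1}(xb_l)$ has norm greater than $\eps$. Let $a'\le a$ be the spectral projection of $yy^*$ for $(\eps^2,\infty)$, and let $z_l$ be its central support. Choose an isometry $v_l$ with $v_lv_l^*=a'+I-z_l$, and put $x_l=xz_l$. Then \eqref{eq3.3} holds, by $Z(M)$-modularity of $S_{l-1}$.

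Put $W_0=I$, $W_l=v_1\cdots v_l$ and $\beta_l=W_{l-1}x_lb_l$. For $l<m$, the product $\beta_l^*\beta_m$ contains the factor $x_l^*v_l=0$. Therefore $\|\sum_l\pm\beta_l\|\le1$ for every choice of signs. Averaging over the signs gives
\[
\sum_{l=1}^NW_N^*S_0(\beta_l)S_0(\beta_l)^*W_N\le C^2I.
\]
On the other hand $W_N^*S_0(\beta_l)=v_N^*\cdots v_{l+1}^*y_l$, so each summand dominates $\eps^2z_N$ by \eqref{eq3.3}. Thus $N\eps^2\le C^2$.
\end{proof}

Take a state $\varphi$ as in Lemma \ref{central}, with centralizer $M_\varphi$ and modular group $\sigma$, and write $\|x\|_\varphi=\varphi(x^*x)^{1/2}$. For an entire analytic element $a$ and any $x\in M$ we have the standard relations
\begin{equation}\label{eq3.4}
\|xa\|_\varphi\le\|\sigma_{i/2}(a)\|\,\|x\|_\varphi,\quad
\varphi(xa)=\varphi(\sigma_i(a)x),\quad
\varphi(a^*x)=\varphi(x\sigma_i(a)^*).
\end{equation}
Choose an increasing sequence of unital matrix subalgebras $\bb M_2\subseteq\bb M_4\subseteq\cdots$ of $M_\varphi$ with increasing diagonals. These diagonals commute, so we may fix $S\in K$ which is modular with respect to all of them. We abbreviate $D_S$ to $D$.

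For $k$ a power of $2$, let $q_1,\dots,q_k$ be the minimal diagonal projections of $\bb M_k$. They are equivalent in $M_\varphi$, and $Z(M)\subseteq M_\varphi$. So for each central projection $e$ we have $\varphi(q_le)=\varphi(e)/k$, and
\begin{equation}\label{eq3.5}
|\varphi(xq_le)|=|\varphi(q_lex)|=|\varphi(q_lexq_le)|\le\|xe\|\,\varphi(e)/k,\qquad x\in M.
\end{equation}
Let $\zeta_1,\dots,\zeta_k$ be independent and uniformly distributed on the unit circle, with expectation $\bb E_k$. Define a random unitary in $M_\varphi$ by
\[
v=\sum_{l=1}^k\zeta_lq_l.
\]

\begin{lem}\label{phases}
Let $t,b\in M$ be contractions, let $r\in M$, and put $V=tv$. For fixed integers $n\ge1$ and $m,j\ge0$,
\[
\lim_{k\to\infty}\bb E_k\,\varphi\bigl(V^{*m}D(V^n,b)\,r\,vV^j\bigr)=0.
\]
\end{lem}

\begin{proof}
We first replace the outer copies of $t$ by analytic elements. Given $\delta>0$, we choose entire analytic contractions $t_1,t_2,\dots$, independent of $k$ and $v$, so that the products $P_0(v)=I$ and $P_s(v)=t_svP_{s-1}(v)$ satisfy
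\[
\|V^s-P_s(v)\|_\varphi\le s\delta .
\]
This can be done inductively. Indeed,
\[
V^s-P_s(v)=V\bigl(V^{s-1}-P_{s-1}(v)\bigr)+(t-t_s)vP_{s-1}(v),
\]
and by \eqref{eq3.4} the last term has $\|\cdot\|_\varphi$-norm at most $\|t-t_s\|_\varphi\prod_{s'<s}\|\sigma_{i/2}(t_{s'})\|$. Put
\[
\omega_v(x)=\varphi\bigl(P_m(v)^*x\,r\,vP_j(v)\bigr),\qquad x\in M.
\]
The expectation in the statement differs from $J_k=\bb E_k\,\omega_v(D(V^n,b))$ by at most $2C\|r\|(m+j)\delta$. It is therefore enough to prove that $J_k\to0$ for fixed $\delta$.

Put $\gamma=V^{n-1}t$. Since $S(q_lb)=q_lS(b)$, we have
\[
D(V^n,b)=\sum_{l=1}^k\zeta_lD(\gamma,q_lb).
\]
Now $\gamma$ is a polynomial in $\zeta_1,\dots,\zeta_k$ which does not involve their conjugates. Thus $\zeta_lD(\gamma,q_lb)$ is a polynomial in $\zeta_l$ with no constant term. Let $v_{(l)}$ be obtained from $v$ by replacing $\zeta_l$ with $1$. The functional $\omega_{v_{(l)}}$ does not depend on $\zeta_l$, and so
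\begin{equation}\label{eq3.6}
J_k=\sum_{l=1}^k\bb E_k\,\zeta_l\,(\omega_v-\omega_{v_{(l)}})\bigl(D(\gamma,q_lb)\bigr).
\end{equation}

We have $v-v_{(l)}=(\zeta_l-1)q_l$. Changing one occurrence of $v$ at a time expresses $\omega_v-\omega_{v_{(l)}}$ as a sum of $m+j+1$ functionals, each of the form
\[
x\mapsto\varphi(\beta x\beta'q_la)\qquad\text{or}\qquad x\mapsto\varphi(a^*q_l\beta x\beta').
\]
Here $\|\beta\|\|\beta'\|\le2\|r\|$, while $a$ is a product of unitaries from $M_\varphi$ and of distinct elements among $t_1,\dots,t_{\max(m,j)}$. The norms $\|\sigma_i(a)\|$ are thus bounded independently of $k$, $l$ and $v$. By \eqref{eq3.4} and \eqref{eq3.5} there is a constant $L$, also independent of $k$, $l$ and $v$, such that
\begin{equation}\label{eq3.7}
|(\omega_v-\omega_{v_{(l)}})(xe)|\le L\|xe\|\,\varphi(e)/k
\end{equation}
for all $x\in M$ and all central projections $e$.

Fix $\eps>0$. We apply Lemma \ref{nested} to the elements $q_lb$, which satisfy $\sum_l(q_lb)^*q_lb\le I$. Use \eqref{eq3.7} in \eqref{eq3.6}, once with $e=I-z(q_lb)$ and once with $e=z(q_lb)$. This gives
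\[
|J_k|\le\frac Lk\sum_{l=1}^k\bigl(8\eps+2C\varphi(z(q_lb))\bigr)\le8L\eps+\frac{2LC^3}{k\eps^2}.
\]
Let $k\to\infty$ and then $\eps\to0$.
\end{proof}

\begin{pro}\label{III}
A countably decomposable type {\rm III} von Neumann algebra has the averaging property.
\end{pro}

\begin{proof}
As noted in Section \ref{sec2}, it suffices to consider a $Z(M)$-modular $T$. We show that the map $S\in K(T)$ chosen above is a module map. If $(I-b)S(b)=0$ for all projections $b$, then $S(b)=bS(b)=bS(I)$ for all projections, and we are done.

Suppose instead that $y=(I-b)S(b)\ne0$ for some projection $b$. Let $a\le I-b$ be a nonzero spectral projection of $yy^*$ on which $yy^*$ is bounded below, and let $z$ be its central support. Choose $t$ with $t^*t=z$ and $tt^*=a$. Then $t^*S(b)$ is right invertible in $Mz$, so there is $r\in M$ with
\begin{equation}\label{eq3.8}
bt=0,\qquad t^*S(b)r=z.
\end{equation}
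Put $V=tv$, so that $V^*V=z$ and $bV=0$. Fix $N\ge1$ and define
\[
X=\sum_{n=1}^NV^nb,\qquad Y=\sum_{m=1}^{2N}V^m,\qquad Y'=\sum_{j=0}^{N-1}V^j,
\]
and
\[
\Gamma_k=\bb E_k\,\varphi\bigl(Y^*S(X)\,r\,vY'\bigr).
\]
The operators $V^nb$ have orthogonal ranges, so $\|X\|\le\sqrt N$. The law of $v$ is invariant under multiplication by scalars of modulus one. Hence $\bb E_k\|Y\|_\varphi^2\le2N$ and $\bb E_k\|Y'\|_\varphi^2\le N$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq3.9}
|\Gamma_k|\le\sqrt2\,C\|r\|N^{3/2}.
\end{equation}
The same invariance removes from $\Gamma_k$ all terms except those with $m=n+1+j$. Thus
\[
\Gamma_k=\sum_{n=1}^N\sum_{j=0}^{N-1}\bb E_k\,\varphi\bigl(V^{*(n+1+j)}S(V^nb)\,r\,vV^j\bigr).
\]
By Lemma \ref{phases}, replacing $S(V^nb)$ with $V^nS(b)$ changes this sum by an amount tending to $0$ as $k\to\infty$. After this replacement, \eqref{eq3.8} shows that each term equals
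\[
\bb E_k\,\varphi\bigl(V^{*j}v^*t^*S(b)r\,vV^j\bigr)=\varphi(z).
\]
So $\Gamma_k\to N^2\varphi(z)$. Since $\varphi(z)>0$, this contradicts \eqref{eq3.9} for large $N$.
\end{proof}

\section{The general case}\label{sec4}

By type decomposition and comparison theory, every von Neumann algebra is a direct product of algebras $B(H)\ovl\otimes P$, where $P$ is countably decomposable and is either abelian, of type II$_1$ or of type III. We now check that the averaging property survives both constructions. Our maps are not assumed to be normal, so the second of them needs some care.

\begin{lem}\label{perm}
The averaging property passes to direct products, and from $P$ to $B(H)\ovl\otimes P$.
\end{lem}

\begin{proof}
Let $M=\prod_\lambda Mz_\lambda$, where each $Mz_\lambda$ has the property, and let $T\in\cl L(M)$. We may assume that $T$ is $Z(M)$-modular, so that each member of $K(T)$ maps each $Mz_\lambda$ to itself. Averaging over isometries $v+I-z_\lambda$, with $v$ an isometry of $Mz_\lambda$, we obtain members of $K(T)$ which are module maps on any prescribed finite set of summands. By compactness some $S\in K(T)$ is a module map on every summand. Then $z_\lambda S(x)=S(xz_\lambda)=z_\lambda xS(I)$ for all $\lambda$, so $S$ is a module map.

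Now let $M=B(H)\ovl\otimes P$, with matrix units $e_{ij}$ for $B(H)$, and let $T\in\cl L(M)$. The signed permutation matrices which differ from the identity in finitely many entries form a locally finite group whose span contains each $e_{ij}$. So there is $S_0\in K(T)$ which is modular for all the $e_{ij}$. Let $(\nu_\alpha)$ be the net of Lemma \ref{net} for $P$, and let $S$ be a cluster point of $\int S_0^{I\otimes v}\,d\nu_\alpha(v)$. Then $S$ is still modular for the $e_{ij}$. For $x\in M$, each matrix entry of $p\mapsto S_0((I\otimes p)x)$ belongs to $\cl L(P)$, so $S$ is also $(I\otimes P)$-modular. Hence $S$ is $e_FMe_F$-modular for each finite set $F$ of indices, where $e_F=\sum_{i\in F}e_{ii}$.

Fix $x\in M$ and an index $i$. For $F\ni i$, write $e_{ii}x(I-e_F)=a_Fw_F$, where $a_F=(e_{ii}x(I-e_F)x^*e_{ii})^{1/2}$ and $w_F$ is a partial isometry. Then
\[
e_{ii}S(x)=S(e_{ii}xe_F)+S(a_Fw_F)=e_{ii}xe_FS(I)+a_FS(w_F).
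\]
As $F$ increases, $a_F\to0$ strongly while $S(w_F)$ remains bounded. Thus $e_{ii}S(x)=e_{ii}xS(I)$ for every $i$, and $S$ is a module map.
\end{proof}

\begin{thm}\label{proj}
Every von Neumann algebra $M$ has the averaging property. There is a linear contraction $\rho\colon\cl L(M)\to M$ such that $R_{\rho(T)}\in K(T)$ and
\begin{equation}\label{eq4.1}
\rho(R_x)=x,\qquad\rho(T\circ R_x)=x\rho(T),\qquad\rho(R_x\circ T)=\rho(T)x
\end{equation}
for all $T\in\cl L(M)$ and $x\in M$.
\end{thm}

\begin{proof}
The first assertion follows from Propositions \ref{II1} and \ref{III}, the abelian case, and Lemma \ref{perm}. Take the net of Lemma \ref{net} and define $\rho(T)$ by
\begin{equation}\label{eq4.2}
\lim_\alpha\int v^*T(vx)\,d\nu_\alpha(v)=x\rho(T),\qquad x\in M.
\end{equation}
The case $x=I$ shows that $\rho$ is a linear contraction satisfying the first and third identities of \eqref{eq4.1}. The left side of \eqref{eq4.2} is $\rho(T\circ R_x)$, which gives the second.
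\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Let $M$ be a von Neumann algebra. There are linear contractions $h_n\colon\cl L^n(M,M)\to\cl L^{n-1}(M,M)$, $n\ge1$, such that
\begin{equation}\label{eq4.3}
\partial h_n\phi+h_{n+1}\partial\phi=\phi,\qquad\phi\in\cl L^n(M,M).
\end{equation}
In particular, every bounded $n$-cocycle $\phi$ has a primitive $\xi=h_n\phi$ which depends linearly on $\phi$ and satisfies $\|\xi\|\le\|\phi\|$.
\end{thm}

\begin{proof}
Define
\begin{equation}\label{eq4.4}
h_n\phi(x_1,\dots,x_{n-1})=\rho\bigl(\phi(\,\cdot\,,x_1,\dots,x_{n-1})\bigr).
\end{equation}
Then $h_n$ is a linear contraction. Apply $\rho$ to both sides of \eqref{eq2.1}, regarded as maps in the variable $x_0$. With $\xi=h_n\phi$, the identities \eqref{eq4.1} give
\begin{align*}
h_{n+1}\partial\phi(x_1,\dots,x_n)={}&\phi(x_1,\dots,x_n)-x_1\xi(x_2,\dots,x_n)\\
&-\sum_{j=1}^{n-1}(-1)^j\xi(x_1,\dots,x_jx_{j+1},\dots,x_n)\\
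&-(-1)^n\xi(x_1,\dots,x_{n-1})x_n.
\end{align*}
The right side is $(\phi-\partial\xi)(x_1,\dots,x_n)$.
\end{proof}

\begin{rem}
The same proof allows coefficients in any von Neumann algebra $N\supseteq M$ with a faithful normal conditional expectation $E$ onto $M$. For bounded $T\colon M\to N$, define $\rho(T)$ as the ultraweak limit of $\int v^*T(v)\,d\nu_\alpha(v)$ along a fixed ultrafilter refining the net. Applying \eqref{eq4.2} to the maps $x\mapsto E(T(x)c)$, $c\in N$, shows that $\rho(T\circ R_x)=x\rho(T)$ for $x\in M$. The other two identities of \eqref{eq4.1} clearly hold, for $x\in N$.$\hfill\square$
\end{rem}

\begin{pro}\label{sharp}
The bound in Theorem \ref{main} is optimal, in the following sense.
\begin{itemize}
\item[\rm(i)] For every $M$ and every even $n\ge2$, there is an $n$-cocycle of norm $1$ all of whose primitives have norm at least $1$.
\item[\rm(ii)] If $M$ is not of finite type {\rm I} and $n\ge1$, then every linear map assigning a primitive to each $n$-cocycle has norm at least $1$.
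\end{itemize}
\end{pro}

\begin{proof}
(i) For even $n$, the map $\phi(x_1,\dots,x_n)=x_1\cdots x_n$ is a cocycle, and every $(n-1)$-cochain $\xi$ satisfies $\partial\xi(I,\dots,I)=\xi(I,\dots,I)$.

(ii) By (i) we may assume that $n$ is odd. There is a nonzero central projection $z$ such that $Mz$ contains a unital copy of $\bb M_k$ for every $k$. Fix $k$, and let $p_1,\dots,p_k$ be the minimal diagonal projections of this copy. Choose a state $f$ on $M$ which is supported under $z$ and is a product state on $Mz=\bb M_k\otimes(\bb M_k'\cap Mz)$, tracial on $\bb M_k$. The maps
\[
\phi_l(x_1,\dots,x_n)=x_1\cdots x_{n-1}(x_np_l-p_lx_n)
\]
are the coboundaries of $x_1\cdots x_{n-1}p_l$. They have norm at most $1$ and sum to $0$. So linearly chosen primitives $\xi_l$ also sum to $0$, as do the elements $c_l=\xi_l(I,\dots,I)$. We claim that
\begin{equation}\label{eq4.5}
\|\xi_l\|\ge|1-k^{-1}+f(c_l)|.
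\end{equation}

If $n=1$, then $c_l=\xi_l$ and $c_l-p_l$ is central. The state $kf(p_l\,\cdot)$ takes the value $1-k^{-1}+f(c_l)$ at $c_l$, which proves \eqref{eq4.5}. If $n\ge3$, evaluating $\partial\xi_l=\phi_l$ at $(I,\dots,I,u)$ gives
\[
\xi_l(I,\dots,I,u)=up_l-p_lu+c_lu,\qquad u\in\cl U(\bb M_k).
\]
Apply the norm one functional $kf(p_lu^*\,\cdot)$ and integrate over $u$ with respect to Haar measure. The result is again $1-k^{-1}+f(c_l)$, and \eqref{eq4.5} follows.

Some $f(c_l)$ has nonnegative real part, so $\|\xi_l\|\ge1-k^{-1}$ for that $l$. Since $k$ was arbitrary, the proof is complete.
\end{proof}

\begin{rem}
In odd degrees a nonlinear choice of primitives may do better. For $n=1$ the constant $1/2$ is attained \cite{Z}. We have not determined the best nonlinear constant for odd $n\ge3$.$\hfill\square$
\end{rem}

\section{Finite algebras}\label{sec5}

The map $\rho$ was obtained by compactness. We now show that, for a finite algebra, it does not depend on any of the choices. Until Theorem \ref{equiv}, we assume that $M$ has a faithful normal tracial state $\tau$ and is either of type II$_1$ or homogeneous of type I$_k$. We write $E_Z$ for the center-valued trace and fix $T\in\cl L(M)$. A \emph{partition} is a finite set of nonzero orthogonal projections with sum $I$.

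\begin{lem}\label{corner}
For each nonzero projection $p\in M$ there are an element $y_p\in M$ and a net $(\lambda_\alpha)$ of finitely supported probability measures, on the unitaries of $pMp$ with finite spectrum, such that ultraweakly
\[
\lim_\alpha\int T(bw)w^*\,d\lambda_\alpha(w)=y_pb,\qquad b\in Mp.
\]
\end{lem}

\begin{proof}
Take the net given by Theorem \ref{proj} and Lemma \ref{net} for the opposite algebra of $pMp$. Unitaries with finite spectrum are norm dense, so we may assume that the measures are supported on them. After passing to a subnet, the limit $\Theta(b)\in Mp$ exists for every $b\in Mp$.

For $a,b\in Mp$, the map $x\mapsto a^*T(bx)p$ belongs to $\cl L(pMp)$. The choice of the net therefore gives $a^*\Theta(bx)=a^*\Theta(b)x$ for $x\in pMp$, and hence $\Theta(bx)=\Theta(b)x$. If $b=s|b|$ is the polar decomposition, then $\Theta(b)=\Theta(s)|b|$, so $\|\Theta(b)\|_2\le\|T\|\|b\|_2$. Thus $\Theta$ extends to a bounded operator on $L^2(M)p$ commuting with the right action of $pMp$. Such an operator is left multiplication by an element of $M$.
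\end{proof}

Fix a choice of $y_p$ for each $p$, and for a partition $\cl P$ put
\[
\Lambda(\cl P)=\sum_{p\in\cl P}\tau(y_pE_Z(p)).
\]
We will compare any two module maps in $K(T)$ with this one number.

\begin{lem}\label{step}
Let $\cl P$ be a partition and let $c,\delta>0$. Suppose that $R_y\in K(T)$ and $|\tau(y)-\Lambda(\cl P)|>c$. Then there are a finitely supported probability measure $\nu$ on $\cl U(M)$ and a unitary $w$ with finite spectrum, commuting with $\cl P$, such that
\begin{gather}
\Bigl\|\int upu^*\,d\nu(u)-E_Z(p)\Bigr\|\le\delta,\qquad p\in\cl P,\label{eq5.1}\\
\int\sum_{p\in\cl P}\|T(upw)w^*p-T(up)p\|_2^2\,d\nu(u)\ge c^2.\label{eq5.2}
\end{gather}
In the type {\rm I}$_k$ case we may also require that $\int uxu^*\,d\nu(u)=E_Z(x)$ for all $x\in M$.
\end{lem}

\begin{proof}
By Dixmier's approximation theorem there is a finitely supported measure $\nu'$ satisfying \eqref{eq5.1}. We decrease $\delta$ first, so that $\delta\sum_p\|y_p\|$ is as small as we wish. In the type I$_k$ case we take for $\nu'$ the uniform measure on a finite irreducible subgroup of $\cl U(\bb M_k)$, which implements $E_Z$ exactly.

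Next choose a finitely supported $\nu''$ so that $\int T^u\,d\nu''(u)$ is ultraweakly close to $R_y$ at the finitely many points $sp$, where $s\in\operatorname{supp}\nu'$ and $p\in\cl P$. Let $\nu$ be the law of $u's$, where $u'$ and $s$ are independent with laws $\nu''$ and $\nu'$. Then $\nu$ inherits \eqref{eq5.1} and the last assertion from $\nu'$. Moreover
\[
A=\int\sum_p\tau\bigl(u^*T(up)p\bigr)\,d\nu(u)
\]
is as close as we wish to $\tau(y)$.

For $w=\sum_pw_p$, with $w_p\in\cl U(pMp)$, put
\[
B(w)=\int\sum_p\tau\bigl(u^*T(upw)w^*p\bigr)\,d\nu(u).
\]
Average each $w_p$ against the measures of Lemma \ref{corner}. The resulting convex combinations of the numbers $B(w)$ converge to
\[
\sum_p\tau\Bigl(y_p\int upu^*\,d\nu(u)\Bigr),
\]
which is within $\delta\sum_p\|y_p\|$ of $\Lambda(\cl P)$. If all the errors are small enough, it follows that $|B(w)-A|>c$ for some $w$ with finite spectrum. The elements $T(upw)w^*p-T(up)p$, $p\in\cl P$, have orthogonal right supports, so \eqref{eq5.2} follows from the Cauchy--Schwarz inequality.
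\end{proof}

\begin{pro}\label{unique}
The set $K(T)$ contains only one module map.
\end{pro}

\begin{proof}
Suppose that $R_y,R_{y'}\in K(T)$ with $y\ne y'$. After multiplying $T$ on the right by $(y-y')^*$, we may assume that $|\tau(y)-\tau(y')|>2c$ for some $c>0$. For every partition, Lemma \ref{step} then applies to at least one of $y$ and $y'$.

We construct successively finer partitions $\cl P_1,\cl P_2,\dots$ as follows. Given $\cl P_n$, take $\nu_n$ and $w_n$ from Lemma \ref{step} with $\delta=2^{-n}$. Then choose a refinement $\cl P_{n+1}$ of $\cl P_n$ whose linear span contains $w_n$. In the type II$_1$ case we also arrange that $E_Z(p)\le2^{-n}I$ for all $p\in\cl P_n$.

Fix $N$ and $a\in\cl P_{N+1}$. For $n\le N+1$, let $p_n$ be the member of $\cl P_n$ which dominates $a$. For $n\le N$ there is a scalar $\zeta_n$ of modulus one with $w_np_{n+1}=\zeta_np_{n+1}$. The elements $d_n=\ovl{\zeta}_nw_np_n-p_n$ satisfy
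\[
d_n^*d_n=d_nd_n^*\le4(p_n-p_{n+1})
\]
and
\begin{equation}\label{eq5.3}
\bigl(T(up_nw_n)w_n^*p_n-T(up_n)p_n\bigr)a=T(ud_n)a,\qquad u\in\cl U(M).
\end{equation}
Thus $\|\sum_nd_n^*d_n\|\le4$, and also
\[
\Bigl\|\sum_{n=1}^N\int ud_nd_n^*u^*\,d\nu_n(u)\Bigr\|\le4\Bigl\|\sum_{n=1}^N\int u(p_n-p_{n+1})u^*\,d\nu_n(u)\Bigr\|\le8.
\]
For the last inequality, note that in the type II$_1$ case the $n^{\text{th}}$ integral has norm at most $2\cdot2^{-n}$ by \eqref{eq5.1}. In the type I$_k$ case the sum of the integrals is $E_Z(p_1-a)$.

The map $x\mapsto T(x)a$ from $M$ to $L^2(M)$ has norm at most $\|T\|\tau(a)^{1/2}$. Lemma \ref{groth} therefore gives
\[
\sum_{n=1}^N\int\|T(ud_n)a\|_2^2\,d\nu_n(u)\le12\|T\|^2\tau(a).
\]
Now sum over $a\in\cl P_{N+1}$. By \eqref{eq5.3}, the left side becomes the sum over $n\le N$ of the integrals \eqref{eq5.2}. We conclude that $Nc^2\le12\|T\|^2$ for every $N$, which is impossible.
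\end{proof}

An automorphism $\theta$ of $M$ acts on cochains by
\[
(\theta\cdot\phi)(x_1,\dots,x_n)=\theta\bigl(\phi(\theta^{-1}(x_1),\dots,\theta^{-1}(x_n))\bigr),
\]
and this action commutes with $\partial$.

\begin{thm}\label{equiv}
For a von Neumann algebra $M$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] $M$ is finite.
\item[\rm(ii)] For every $T\in\cl L(M)$, the set $K(T)$ contains exactly one module map.
\item[\rm(iii)] The contractions $h_n$ of Theorem \ref{main} can be chosen to commute with every automorphism of $M$.
\end{itemize}
In particular, if $M$ is finite and $G$ is any group of automorphisms of $M$, then every $G$-invariant $n$-cocycle $\phi$, $n\ge1$, has a $G$-invariant primitive of norm at most $\|\phi\|$.
\end{thm}

\begin{proof}
(i)$\Rightarrow$(ii). Existence is Theorem \ref{proj}. There are central projections $z$, with sum $I$, such that each $Mz$ has a faithful normal tracial state and is of type II$_1$ or homogeneous of type I. Define $T_z\in\cl L(Mz)$ by $T_z(x)=zT(x)$. Then $(T^u)_z=(T_z)^{uz}$ for $u\in\cl U(M)$, so $R_y\in K(T)$ implies $R_{yz}\in K(T_z)$. By Proposition \ref{unique}, each $yz$ is determined by $T$, and hence so is $y$.

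(ii)$\Rightarrow$(iii). For an automorphism $\theta$ we have $K(\theta\cdot T)=\theta\cdot K(T)$ and $\theta\cdot R_y=R_{\theta(y)}$. Uniqueness gives $\rho(\theta\cdot T)=\theta(\rho(T))$, so the maps \eqref{eq4.4} commute with $\theta$.

(iii)$\Rightarrow$(i). Put $E(x)=x-h_1(\partial x)$ for $x\in M$. By \eqref{eq4.3}, $E$ is a linear projection of $M$ onto $Z(M)$. It commutes with inner automorphisms, so $E(uxu^*)=E(x)$ for all unitaries $u$. Therefore $E(xy)=E(yx)$ for all $x,y\in M$. If $z$ is a properly infinite central projection, write $z=p+q$ with $p\sim q\sim z$. Then $z=E(p)+E(q)=2z$, so $z=0$. Thus $M$ is finite.
\end{proof}

\end{document}
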